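\documentclass[11pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{lmodern,microtype,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\renewcommand*{\d}{\mathrm{d}}
\renewcommand*{\epsilon}{\varepsilon}
\renewcommand*{\phi}{\varphi}
\newcommand*{\abs}[1]{\lvert#1\rvert}
\newcommand*{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}
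\title{Manifolds with almost minimal\\ first conformal eigenvalue}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  The Friedlander--Nadirashvili invariant $I_1(M)$ of a closed manifold is obtained by
  maximizing the first normalized Laplace eigenvalue in each conformal class and then
  minimizing over the classes. In every dimension $d\geq3$, $d\neq4$, we prove that
  $I_1(M)=I_1(\Sph^d)$ exactly when $M$ is diffeomorphic to $\Sph^d$ or to a connected sum of
  linear sphere bundles over the circle, and that all other manifolds are separated from
  this value by a gap depending only on $d$. In dimension four, the manifolds below the gap
  are determined up to $h$-cobordism. It follows that $I_1$ is nontrivial in every dimension,
  distinguishes exotic spheres from the standard one, and, contrary to a conjecture of
  Karpukhin and Medvedev, is not a cobordism invariant. The proof turns the eigenvalue bound
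  into a negatively curved manifold with boundary $M$.
\end{abstract}
\tableofcontents

\section{Introduction and main results}

\subsection{The Friedlander--Nadirashvili invariant}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $d\geq2$, orientable or
not. Its first conformal eigenvalue is
\[
  \Lambda_1(M,[g])=\sup_{\tilde g\in[g]}\lambda_1(\tilde g)\Vol_{\tilde g}(M)^{2/d}.
\]
By the theorem of Hersch and El Soufi--Ilias \cite{EI}, the value for the round sphere is
$\Lambda_1(\Sph^d)=d\Vol(\Sph^d)^{2/d}$. Concentrating the metric near a point gives
\begin{equation}\label{eq:lower}
  \Lambda_1(M,[g])\geq\Lambda_1(\Sph^d);
\end{equation}
see \cite{FN,CE}. Petrides \cite{Pet1,Pet2} proved that \eqref{eq:lower} is strict unless
$(M,[g])$ is the round sphere. This strictness prevents maximizing sequences from
concentrating, and the existence theory for maximizers rests on it
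\cite{Pet1,Vin2,Vin3}.

To measure how much of the difference in \eqref{eq:lower} is forced by the manifold itself,
Friedlander and Nadirashvili \cite{FN} introduced the diffeomorphism invariant
\[
  I_1(M)=\inf_{[g]}\Lambda_1(M,[g])\geq I_1(\Sph^d)=\Lambda_1(\Sph^d).
\]
For surfaces, $I_1(M)=I_1(\Sph^2)$ if and only if the Euler characteristic is even. This is
due to Petrides \cite{Pet1} in the orientable case and to Karpukhin and Medvedev \cite{KM} in
general. These are the surfaces that bound, and Karpukhin and Medvedev conjectured that $I_1$
is a cobordism invariant. For $d\geq3$, Jammes \cite{Jam} bounded $I_1(M)$ from above in terms
of $d$. To our knowledge, no manifold of dimension $d\geq3$ was known to satisfy
$I_1(M)>I_1(\Sph^d)$.

We call $M$ a \emph{Schottky manifold} if it is diffeomorphic to the boundary of a
$(d+1)$-ball with finitely many $1$-handles attached. Equivalently, $M$ is $\Sph^d$ or a
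connected sum of copies of the two linear $\Sph^{d-1}$-bundles over the circle.

\begin{theorem}\label{thm:main}
  For every $d\geq3$ there is $\epsilon_d>0$ with the following property. For a closed
  connected smooth $d$-manifold $M$, consider the conditions
  \begin{enumerate}[label=\textup{(\roman*)}]
    \item $M$ is a Schottky manifold;
    \item $I_1(M)=I_1(\Sph^d)$;
    \item $I_1(M)<I_1(\Sph^d)+\epsilon_d$.
  \end{enumerate}
  Then \textup{(i)} $\Rightarrow$ \textup{(ii)} $\Rightarrow$ \textup{(iii)}, and
  \textup{(iii)} implies that $\pi_1(M)$ is free and $M$ is smoothly $h$-cobordant to a
  Schottky manifold. The three conditions are equivalent, except possibly when $d=4$ and
  $\pi_1(M)$ is a free group of rank at least two.
\end{theorem}

No curvature or compactness assumption is imposed on the conformal classes. The simplest case
of the theorem is a differentiable sphere theorem, valid in dimension four as well.

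\begin{corollary}\label{cor:sphere}
  Let $d\geq3$. If $\pi_1(M)$ is finite and
  $\Lambda_1(M,[g])<\Lambda_1(\Sph^d)+\epsilon_d$ for some $[g]$, then $M$ is diffeomorphic to
  $\Sph^d$. In particular, every exotic sphere $\Sigma^d$ satisfies
  $I_1(\Sigma^d)\geq I_1(\Sph^d)+\epsilon_d$.
\end{corollary}

\begin{corollary}\label{cor:cobordism}
  Let $d\geq3$. The inequality $I_1(M)\geq I_1(\Sph^d)+\epsilon_d$ holds for $\mathbb{RP}^d$,
  for the torus $\mathbb{T}^d$, and for $\Sph^k\times\Sph^{d-k}$ with $2\leq k\leq d-2$. Thus
  $I_1$ is not a cobordism invariant in any dimension $d\geq3$.
\end{corollary}

\begin{remark}
  The two-dimensional Schottky manifolds are the surfaces of even Euler characteristic. So the
  equivalence of (i) and (ii) does extend the theorem of \cite{KM}. It is only in dimension
  two that being a Schottky manifold is the same as being a boundary.
\end{remark}

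\subsection{Negatively curved fillings via almost conformal maps}

From now on, $d\geq3$. We work under the hypothesis
\begin{equation}\label{eq:H}
  \Lambda_1(M,[g])^{d/2}<(1+\delta)\,\Lambda_1(\Sph^d)^{d/2}. \tag{$\mathrm{H}_\delta$}
\end{equation}
The round sphere is the boundary at infinity of hyperbolic space. The main step towards
Theorem~\ref{thm:main} is that \eqref{eq:H} forces a similar structure on $M$.

\begin{theorem}\label{thm:filling}
  For every $\tau\in(0,1)$ there is $\delta=\delta(d,\tau)>0$ such that, if \eqref{eq:H}
  holds, then $M$ is diffeomorphic to the boundary of a compact connected Riemannian manifold
  with strictly convex boundary and sectional curvatures in $[-1-\tau,-1+\tau]$.
\end{theorem}

The points of the filling come from maps $M\to\Sph^d$. We normalize the volume measure and
the conformally invariant energy by
\[
  m=\frac{v_g}{d^{d/2}\Vol(\Sph^d)},\qquad E[u]=\int_M\abs{\d u}^d\,\d m .
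\]
A smooth map $u\colon M\to\Sph^d$ of odd degree (that is, of degree one modulo two) has
$E[u]\geq1$. We call it an \emph{$\eta$-bubble} if $E[u]\leq1+\eta$. Every manifold carries
bubbles concentrated near a point. Composing with a M\"obius transformation spreads a bubble
over a larger part of $M$, at the price of increasing $\eta$. Under \eqref{eq:H}, this loss
can be undone.

\begin{theorem}\label{thm:improve}
  There is a constant $C_d$ such that for all $t,\epsilon\in(0,1)$ the following holds with
  some $\eta_0=\eta_0(d,t,\epsilon)>0$. Suppose that $0<\delta,\eta\leq\eta_0$, that
  \eqref{eq:H} holds, and that $u$ is an $\eta$-bubble. Then there is a
  $C_d(\delta+t\eta)$-bubble $v$ with
  \[
    \int_M\bigl|\abs{\d v}^d-\abs{\d u}^d\bigr|\,\d m\leq\epsilon .
  \]
\end{theorem}

The proof starts from the point of view of Vinokurov \cite{Vin2,Vin3}, in which sphere-valued
maps arise as multipliers in a relaxed eigenvalue problem. Here a separation argument
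provides a low-energy map that is almost balanced with respect to a measure attached to $u$.
The dimension of its target is not controlled, and we show that the extra components can be
removed at a cost of order $\delta+t\eta$.

Theorem~\ref{thm:improve} lets us move bubbles indefinitely in every M\"obius direction. As a
result, the functions $\abs{\d u}^{d/2}$ lie close to a complete $(d+1)$-dimensional
submanifold of $L^2(M)$, which yields the filling. A capacity argument then shows that the
limit set of its fundamental group is totally disconnected and has simply connected
complement.

\subsection{Discussion of the remaining cases}

The constant $\epsilon_d$ comes from compactness arguments and is not explicit. For $d=4$ and
a nonabelian free fundamental group we obtain only an $h$-cobordism, because the smooth
$s$-cobordism theorem is not available there. We do not compute $I_1(M)$ for any manifold above
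the gap. In particular, we do not address the two-dimensional case of the conjecture of
\cite{KM}, which predicts $I_1=12\pi$ for surfaces of odd Euler characteristic.

\section{Preliminaries}

We write $\sigma$ for the uniform probability measure on $\Sph^d$. Norms of measures are total
variation norms, and norms of matrices are Hilbert--Schmidt norms. The letter $C$ denotes
constants depending only on $d$.

\subsection{Balanced maps}

We use the following known inequality.

\begin{proposition}\label{prop:potential}
  Let $\alpha>0$ and $V$ be smooth real functions on $M$. If the quadratic form
  $\int(\alpha\abs{\d\phi}^2-V\phi^2)\,\d v_g$ has index at most one, then
  \[
    \int_M V\,\d v_g\leq\Lambda_1(M,[g])\,\norm{\alpha}_{L^{d/(d-2)}(v_g)} .
  \]
\end{proposition}

For $V>0$, this is the equality of the conformal and two-weight suprema in
\cite[Theorem~1.4]{Vin2}. Grigor'yan, Nadirashvili and Sire \cite{GNS} showed that, on a closed
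Riemannian manifold, the supremum of $\int V$ under a bound on the index of $\Delta-V$ is
unchanged if $V$ is allowed to change sign; see also \cite[Section~1.1]{Vin1}. Applying their
result to the metric $\alpha^{2/(d-2)}g$ gives the general case.

On surfaces, statements like the next one are deduced in \cite{KNPS} from the min-max theory
of \cite{KS}.

\begin{lemma}\label{lem:balanced}
  Assume \eqref{eq:H}, and let $\mu$ be a probability measure on $M$ with bounded density.
  Then for some $n$ there is a smooth map $X\colon M\to\Sph^n$ with $E[X]\leq1+\delta$ and
  $\abs{\int X\,\d\mu}\leq\delta$.
\end{lemma}

\begin{proof}
  Choose $L>\Lambda_1(M,[g])$ with $L^{d/2}<(1+\delta)\Lambda_1(\Sph^d)^{d/2}$, and let
  $\epsilon>0$. The triples $(\abs{X}^2,\abs{\d X}^2,\abs{\int X\d\mu}^2)$, where $X$ ranges
  over smooth maps into Euclidean spaces of all dimensions, form a convex cone in
  $C^0(M)\times L^{d/2}(v_g)\times\R$. We claim that it meets the open convex set
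  \[
    \{(a,b,c):\ \norm{a-1}_\infty<\epsilon,\ \norm{b_+}_{d/2}<L,\ c<\epsilon\}.
  \]
  For small $\epsilon$, the corresponding map $X/\abs{X}$ then has the required properties.

  If the two sets are disjoint, the Hahn--Banach theorem gives a signed measure $V$, a function
  $0\leq\alpha\in L^{d/(d-2)}$ and a number $\gamma\geq0$, not all zero, such that
  \begin{gather}
    \int\alpha\abs{\d\phi}^2\d v_g-\int\phi^2\d V+\gamma\Bigl(\int\phi\,\d\mu\Bigr)^2\geq0
    \qquad\forall\phi\in C^\infty(M),\label{eq:HB1}\\
    V(M)\geq L\norm{\alpha}_{d/(d-2)}+\epsilon\norm{V}+\epsilon\gamma .\label{eq:HB2}
  \end{gather}
  Embed $M$ in a Euclidean space, and for a small vector $s$ let $\psi_s(x)$ be the point of
  $M$ nearest to $x+s$. Apply \eqref{eq:HB1} to $\phi\circ\psi_s$ and average over $s$ against a
  mollifier. Since $s\mapsto\psi_s(x)$ is a submersion, the averages of $(\psi_s)_*V$ and
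  $(\psi_s)_*(\alpha v_g)$ have smooth densities. As the support of the mollifier shrinks,
  $\psi_s\to\mathrm{id}$ in $C^1$ and $(\psi_s)_*\mu\to\mu$ in $L^2$. Hence the last term in
  \eqref{eq:HB1} contributes at most $2\gamma(\int\phi\,\d\mu)^2+o(1)\int\phi^2\d v_g$.

  We thus obtain smooth functions $\alpha'>0$ and $V'$ with
  $\norm{\alpha'}_{d/(d-2)}\leq\norm{\alpha}_{d/(d-2)}+o(1)$ and $\int V'\d v_g=V(M)-o(1)$, whose
  quadratic form is nonnegative on $\{\int\phi\,\d\mu=0\}$. By
  Proposition~\ref{prop:potential}, $V(M)\leq\Lambda_1(M,[g])\norm{\alpha}_{d/(d-2)}$. Then
  \eqref{eq:HB2} forces $\alpha$, $V$ and $\gamma$ to vanish, a contradiction.
\end{proof}

\subsection{Analysis on bubbles}\label{sec:bubbles}

Since $\abs{\d u}^d\geq d^{d/2}\abs{\det\d u}$, the area formula gives
\begin{equation}\label{eq:area}
  \int_M\phi\,\abs{\d u}^d\,\d m\geq\int_{\Sph^d}\sum_{x\in u^{-1}(y)}\phi(x)\,\d\sigma(y)
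\end{equation}
for every smooth $u\colon M\to\Sph^d$ and every Borel function $\phi\geq0$. An $\eta$-bubble
is surjective, so the measure $\nu_u=u_*(\abs{\d u}^dm)$ satisfies
\begin{equation}\label{eq:nu}
  \nu_u\geq\sigma,\qquad\norm{\nu_u-\sigma}\leq\eta .
\end{equation}

In the rest of this subsection we consider a sequence of $\eta$-bubbles $u$ with
$0<\eta\to0$. The manifolds $(M,g)$ may vary along the sequence, and we suppress the index.

Let $G\subset\Sph^d$ be the set of $y$ such that $\pm y$ are regular values and
$\nu_u(B)\leq(1+\sqrt\eta)\sigma(B)$ for all balls $B$ centered at $\pm y$. By \eqref{eq:nu}
and the maximal inequality, $\sigma(G)\to1$ and $\nu_u(\Sph^d\setminus G)\to0$. Near a regular
value, $\nu_u$ has the continuous density
$\sum_{u^{-1}(y)}\abs{\d u}^d/(d^{d/2}\abs{\det\d u})$. Therefore every $y\in G$ has exactly
one preimage $\iota(y)$, the map $\iota$ is smooth near $y$, and the conformal distortion of
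$\d u$ on $\iota(G)$ tends to $1$ uniformly. Put
\[
  \mu=\frac{\iota_*(\sigma|_G)}{\sigma(G)},\qquad
  D[f]=d\int_M\abs{\d u}^{d-2}\abs{\d f}^2\,\d m .
\]
Then $\mu$ has bounded density, $\int u\,\d\mu=0$ because $G=-G$, and
$\norm{\mu-\abs{\d u}^dm}\to0$. For Borel sets $A\subset G$, we have uniformly
\begin{equation}\label{eq:conf}
  d\int_{\iota(A)}\abs{\d u}^{d-2}\abs{\d f}^2\,\d m
  =(1+o(1))\int_A\abs{\nabla(f\circ\iota)}^2\,\d\sigma .
\end{equation}
Similarly, $\int_G\abs{\nabla(f\circ\iota)}^d\d\sigma\leq CE[f]$.

\begin{lemma}\label{lem:compact}
  Let $f$ be real Lipschitz functions on $M$ such that $D[f]$ and $\int f\,\d\mu$ are bounded
  along the sequence. Then, after passing to a subsequence, there is $f_\infty\in H^1(\Sph^d)$
  such that
  \[
    \one_G\,f\circ\iota\to f_\infty\ \text{ in }L^2,\qquad
    \one_G\nabla(f\circ\iota)\rightharpoonup\nabla f_\infty\ \text{ weakly in }L^2 .
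  \]
\end{lemma}

\begin{proof}
  By approximation and scaling, we may assume that $f$ is smooth and $D[f]\leq1$. For a regular
  value $s$ of $f$, let $A_s\subset\Sph^d$ be the set where the degree of $u|_{\{f\geq s\}}$ is
  odd. Its boundary lies in $u(\{f=s\})$, so the perimeter measure of $A_s$ is bounded by the
  $(d-1)$-dimensional measure on that set. Define
  \[
    F=\min f+\int_{\min f}^{\max f}\one_{A_s}\,\d s .
  \]
  Then $F=f\circ\iota$ near $G$. Put $\vartheta=u_*(\abs{\d u}^{d-2}\abs{\d f}^2m)$. The area and
  coarea formulas show that $F\in BV(\Sph^d)$ and, for Borel sets $B$,
  \begin{equation}\label{eq:BV}
    \abs{\nabla F}(B)\leq C\int_{u^{-1}(B)}\abs{\d u}^{d-1}\abs{\d f}\,\d m
    \leq C\nu_u(B)^{1/2}\vartheta(B)^{1/2}.
  \end{equation}
  In particular, $\abs{\nabla F}(\Sph^d)\leq C$ and $\abs{\nabla F}(\Sph^d\setminus G)\to0$.

  We now use Hedberg's argument \cite{Hed}. Let $\bar F=\int F\d\sigma$, and let $\vartheta^*$
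  be the maximal function of $\vartheta$. For $y\in G$, summing the $L^1$ Poincar\'e inequality
  over dyadic radii $s$ and using \eqref{eq:BV} gives
  \[
    \abs{F(y)-\bar F}\leq C\sum_s s^{1-d}\abs{\nabla F}(B_s(y))
    \leq C\sum_s\min\bigl\{s^{1-d/2},\,s\,\vartheta^*(y)^{1/2}\bigr\}
    \leq C\vartheta^*(y)^{\frac{d-2}{2d}}.
  \]
  By the maximal inequality, $F-\bar F$ is bounded in $L^q(G)$ for some $q>2$. It follows that
  $\bar F$ is bounded. By compactness in $BV$, a subsequence of $F$ converges in $L^1$ to some
  $f_\infty$, and the $L^q$ bound gives $\one_GF\to f_\infty$ in $L^2$. Finally, $\one_G\nabla F$
  is bounded in $L^2$ by \eqref{eq:conf}, and it differs from $\nabla F$ by a measure whose norm
  tends to zero.
\end{proof}

\begin{corollary}\label{cor:poincare}
  Let $\beta$ be functions on $M$ such that $\beta\geq c\abs{\d u}^{d-2}$ for a fixed $c>0$ and
  $\beta/\abs{\d u}^{d-2}\to1$ in $\mu$-measure. Then, uniformly over all smooth maps $f$ from
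  $M$ to Euclidean spaces of any dimension,
  \begin{multline}\label{eq:P}
    d\int\beta\abs{\d f}^2\d m\geq\bigl(2(d+1)-o(1)\bigr)\int\abs{f}^2\d\mu\\
    -2(d+1)\Bigl|\int f\,\d\mu\Bigr|^2-(d+1)(d+2)\Bigl|\int f\otimes u\,\d\mu\Bigr|^2 .
  \end{multline}
\end{corollary}

\begin{proof}
  All terms are sums over the components of $f$, so it suffices to treat scalar functions.
  Suppose that \eqref{eq:P} fails along a subsequence with a fixed positive number in place of
  $o(1)$, and normalize $\int f^2\d\mu=1$. Then $D[f]$ is bounded and Lemma~\ref{lem:compact}
  applies. Restricting the gradients to subsets of $G$ whose measures tend to $1$ does not change
  their weak limit. So by \eqref{eq:conf}, the lower limit of the left-hand side is at least
  $\int\abs{\nabla f_\infty}^2\d\sigma$. The limiting inequality contradicts the fact that the
  first three distinct eigenvalues of $\Sph^d$ are $0$, $d$ and $2(d+1)$.
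\end{proof}

\begin{lemma}\label{lem:rigid}
  Let $X\colon M\to\Sph^n$ be smooth maps, where $n$ may vary, with $E[X]\leq1+o(1)$ and
  $\abs{\int X\d\mu}\to0$. Put $A=(d+1)\int X\otimes u\,\d\mu\colon\R^{d+1}\to\R^{n+1}$. Then
  \[
    A^*A\to\mathrm{id},\qquad\int\abs{X-Au}^2\d\mu\to0,\qquad E[X-Au]\to0 .
  \]
\end{lemma}

\begin{proof}
  H\"older's inequality gives $D[f]\leq(d+o(1))E[f]^{2/d}$ for every $f$. Applying \eqref{eq:P}
  to $X$ with $\beta=\abs{\d u}^{d-2}$, we get $\abs{A}^2\geq d+1-o(1)$. Since $\abs{A}\leq d+1$
  and $\int u\otimes u\,\d\mu\to\mathrm{id}/(d+1)$,
  \[
    \int\abs{X-Au}^2\d\mu=1-\frac{\abs{A}^2}{d+1}+o(1)\leq o(1).
  \]
  As $\abs{X}=1$, it follows that $\int(\abs{Ay}-1)^2\d\sigma(y)\to0$, so $A^*A\to\mathrm{id}$
  and $E[Au]\to1$. Now \eqref{eq:P} gives $D[\frac12(X+Au)]\geq d-o(1)$, and hence
  $E[\frac12(X+Au)]\geq1-o(1)$. The last claim follows from Clarkson's inequality
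  \begin{equation}\label{eq:clarkson}
    E\bigl[\tfrac12(f_1-f_2)\bigr]+E\bigl[\tfrac12(f_1+f_2)\bigr]
    \leq\tfrac12\bigl(E[f_1]+E[f_2]\bigr).\qedhere
  \end{equation}
\end{proof}

\subsection{Hyperbolic space inside a Hilbert space}\label{sec:model}

We use the ball model of $\Hyp^{d+1}$. For $a\in\Hyp^{d+1}$, let $T_a$ be a M\"obius
transformation of $\Sph^d$ with conformal factor $P_a(y)=(1-\abs{a}^2)/\abs{y-a}^2$. Every
M\"obius transformation has one of these factors. Following Besson, Courtois and Gallot
\cite{BCG}, consider
\[
  \Phi\colon\Hyp^{d+1}\to L^2(\Sph^d,\sigma),\qquad\Phi(a)=P_a^{d/2}.
\]
This is an injective immersion into the unit sphere. It is equivariant for an isometric
linear action of the M\"obius group, and $\langle\Phi(a),\Phi(b)\rangle\to0$ as
$\dist(a,b)\to\infty$. Hence $\Phi$ induces a constant multiple of the hyperbolic metric. Its
image has a uniform tubular neighborhood, on which the nearest point projection has bounded
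derivatives of all orders.

By a \emph{model} in a Hilbert space $\cH$ we mean the image of $\Phi(\Hyp^{d+1})$ under a
linear isometric embedding. The Riemannian metrics induced on submanifolds of $\cH$ will
always be rescaled by the fixed constant that gives the models curvature $-1$. The following
gluing construction is of the kind used in \cite{FMN}.

\begin{lemma}\label{lem:glue}
  There is $r=r(d)>0$ with the following property. Let $\cZ\subset\cH$ be nonempty. Suppose
  that for each $z\in\cZ$ there is a model $W_z$ such that, inside $B_{1/5}(z)$, each of the sets
  $\cZ$ and $W_z$ lies in the $\epsilon$-neighborhood of the other. If $\epsilon$ is small, then
  there is a smooth $(d+1)$-dimensional submanifold $W$, closed in $\cH$, such that
  \begin{itemize}
    \item the Hausdorff distance between $W$ and $\cZ$ is $o(1)$;
    \item for each $z\in\cZ$, the manifold $W$ coincides in $B_r(z)$ with a normal graph over
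      $W_z$, whose $C^l$ norm is $o(1)$ for every $l$.
  \end{itemize}
  Here $o(1)\to0$ as $\epsilon\to0$, at a rate depending only on $d$ and $l$.
\end{lemma}

\begin{proof}
  Let $100r$ be smaller than $1/5$ and than the tubular radius of a model. Denote by $p_z(x)$
  the point of $W_z$ nearest to $x$, and by $Q_z(x)$ the orthogonal projection onto the normal
  space at that point. If $\norm{z-z'}\leq8r$, then $W_z$ and $W_{z'}$ are $2\epsilon$-close in
  $B_{20r}(z)$, so $p_z-p_{z'}=o(1)$ on $B_{4r}(z)$. All derivatives of these maps are bounded.
  By interpolation, $p_z-p_{z'}$ and $Q_z-Q_{z'}$ are $o(1)$ in every $C^l(B_{3r}(z))$.

  Choose a maximal $r$-separated set $\{z_i\}\subset\cZ$. The balls $B_{5r}(z_i)$ have bounded
  overlap, because nearby centers are $\epsilon$-close to a bounded piece of one model. So there
  are smooth functions $\chi_i\geq0$, supported in these balls and with bounded derivatives,
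  whose sum is $1$ on the $3r$-neighborhood of $\cZ$. Put $p=\sum\chi_ip_{z_i}$. Let $Q(x)$ be
  the spectral projection of $\sum\chi_i(x)Q_{z_i}(x)$ for the part of the spectrum near $1$.
  Then $p-p_z$ and $Q-Q_z$ are $o(1)$ in $C^l(B_{3r}(z))$ for all $z\in\cZ$. Define
  \[
    W=\{x:\ \dist(x,\cZ)<2r,\ Q(x)(x-p(x))=0\}.
  \]
  On $B_{3r}(z)$, the equation is equivalent to $Q_z(x)Q(x)(x-p(x))=0$. Write $x=w+\xi$ with
  $w\in W_z$ and $\xi$ normal at $w$. The equation then reads $\xi=\Xi(w,\xi)$, where $\Xi$ is
  normal at $w$ and is $o(1)$ in every $C^l$. The contraction principle and the implicit
  function theorem give the graph property. In particular, $W$ is $o(1)$-close to $\cZ$, and
  therefore closed.
\end{proof}

\begin{remark}\label{rem:project}
  The manifold $W$ is complete and has sectional curvatures $-1+o(1)$. Its nearest point
  projection $p_W$ has bounded derivatives on a uniform neighborhood of $W$. Suppose that a
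  map $F$ from a Euclidean ball to $\cH$ is bounded in $C^3$ and takes values $o(1)$-close to
  $\cZ$. By interpolation, $p_W\circ F-F=o(1)$ in $C^2$ on a smaller ball. So the metrics
  induced by $F$ and by $p_W\circ F$ are $o(1)$-close in $C^1$.
\end{remark}

\section{Proofs of the main results}

\subsection{From the eigenvalue bound to a filling}

\subsubsection{Theorem~\ref{thm:improve}}

Fix $t$ and $\epsilon$. It suffices to consider a sequence of data with $\delta,\eta\to0$ and
to prove the conclusion for all but finitely many terms. We use the notation of
Section~\ref{sec:bubbles}. The constants $C$ do not depend on $t$.

\emph{Step 1: a balanced map.} Let $X_0$ be given by Lemma~\ref{lem:balanced} for $\mu$, and set
$X=(\sqrt{1-t}\,X_0,\sqrt t\,u)$. This map is sphere-valued. By convexity and
$\int u\,\d\mu=0$,
\begin{equation}\label{eq:X}
  E[X]\leq1+\delta+t\eta,\qquad\Bigl|\int X\d\mu\Bigr|\leq\delta,\qquad
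  \abs{\d X}\geq\sqrt t\,\abs{\d u}.
\end{equation}
Let $A$ be as in Lemma~\ref{lem:rigid}. Identify its image with $\R^{d+1}$ by the isometry
$A(A^*A)^{-1/2}$, and write $X=(Y,Z)$, where $Y$ lies in this image and $Z$ is orthogonal to it.
Then
\begin{equation}\label{eq:YZ}
  \int Z\otimes u\,\d\mu=0,\qquad\int\bigl(\abs{Y-u}^2+\abs{Z}^2\bigr)\d\mu\to0,\qquad
  E[Y-u]+E[Z]\to0 .
\end{equation}
In particular, $\abs{\d X}^dm$ and $\abs{\d Y}^dm$ differ from $\mu$ by $o(1)$ in norm. Define
\[
  e=\delta+\int\bigl(\abs{\d X}^d-\abs{\d Y}^d\bigr)\d m+\int\abs{Z}^2\abs{\d Y}^d\d m .
\]
Then $e\to0$, and
\begin{equation}\label{eq:e}
  \int\abs{Z}^2\abs{\d X}^d\d m\leq e,\qquad\int\abs{\d X}^{d-2}\abs{\d Z}^2\d m\leq e .
\end{equation}

\emph{Step 2: the map $v$.} We project $Y$ to the sphere from a well-chosen center, as in
\cite{HKL}. Fix a smooth function $0\leq\psi\leq1$ equal to $1$ on $[0,\frac12]$ and to $0$ on
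$[\frac34,1]$. For $\abs{b}<\frac14$ and $\abs{y}\leq1$, $y\neq b$, put
\[
  \Pi_b(y)=\frac{y-\psi(\abs{y})b}{\abs{y-\psi(\abs{y})b}},\qquad\text{so that}\quad
  \abs{\d\Pi_b(y)}\leq\frac{C}{\abs{y-b}} .
\]
The image of the linear homotopy from $u$ to $Y$ has volume at most
$C\int\abs{Y-u}(\abs{\d u}+\abs{\d Y})^d\d m\to0$. Also, $\abs{y-b}^{-d}$ is locally integrable in
$b\in\R^{d+1}$. By Fubini's theorem, we can choose $b$ outside this image so that
$v=\Pi_b\circ Y$ satisfies
\[
  \int_{\{\abs{Z}>1/2\}}\abs{\d v}^d\d m\leq C\int_{\{\abs{Z}>1/2\}}\abs{\d Y}^d\d m\leq Ce .
\]
The map $v$ is smooth and homotopic to $u$, so it has odd degree. On $\{\abs{Z}\leq\frac12\}$ we
have $v=Y/\abs{Y}$, and thus
\begin{equation}\label{eq:dv}
  (1-\abs{Z}^2)^{1/2}\abs{\d v}\leq\abs{\d Y}.
\end{equation}
It follows that $\int(\abs{\d v}^d-\abs{\d Y}^d)_+\d m\leq Ce$. Since $E[v]\geq1$ and
$E[Y]\to1$, we obtain
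\begin{equation}\label{eq:v}
  E[v]\leq E[X]+Ce,\qquad\int\bigl|\abs{\d v}^d-\abs{\d u}^d\bigr|\,\d m\to0 .
\end{equation}
It remains to prove that $e\leq C(\delta+t\eta)$.

\emph{Step 3: the height function.} For $y\in\Sph^d$, let $h(y)=\min_{v^{-1}(y)}\abs{Z}$. We
claim that
\begin{equation}\label{eq:tail}
  \sigma(\{h>s\})\leq C(e/s^2)^{d/(d-1)},\qquad0<s\leq1 .
\end{equation}
It is enough to bound $\sigma(\{h>2s\})$ when $s\leq\frac14$ and $e/s^2$ is small. By the coarea
formula, \eqref{eq:e} and \eqref{eq:dv}, there is a regular value $s'\in(s,2s)$ of $\abs{Z}$
such that $v(\{\abs{Z}=s'\})$ has $(d-1)$-dimensional measure at most
\[
  \frac Cs\int_{\{\abs{Z}>s\}}\abs{\d X}^{d-1}\abs{\d Z}\,\d m\leq\frac{Ce}{s^2}.
\]
This bounds the perimeter of the set where $v|_{\{\abs{Z}\geq s'\}}$ has odd degree. That set
contains $\{h>2s\}$, and by \eqref{eq:area} its measure is at most
$\int_{\{\abs{Z}>s\}}\abs{\d v}^d\d m\leq Ce/s^2\leq\frac12$. The isoperimetric inequality on
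$\Sph^d$ gives \eqref{eq:tail}.

By \eqref{eq:tail}, the functions $h^2/e$ are uniformly integrable and
$\sigma(\{h>\frac12\})=o(e)$. Since $\norm{\abs{\d v}^dm-\mu}\to0$, there are Borel sets
$S\subset M$ such that $\abs{\d v}^dm\leq(1+o(1))\mu$ on $S$ and
$\int_{M\setminus S}\abs{\d v}^d\d m\to0$. As $v$ is surjective,
$\sigma(\Sph^d\setminus v(S))\to0$. Using \eqref{eq:area} on $v(S)$ and uniform integrability on
its complement, we get
\begin{equation}\label{eq:h}
  \int h^2\d\sigma\leq(1+o(1))\int\abs{Z}^2\d\mu+o(e).
\end{equation}

\emph{Step 4: conclusion.} Write
\[
  \abs{\d X}^d-\abs{\d Y}^d=\frac d2\,\beta\abs{\d Z}^2,\qquad
  \beta=\int_0^1\bigl(\abs{\d Y}^2+s\abs{\d Z}^2\bigr)^{d/2-1}\d s\geq\frac2d\abs{\d X}^{d-2}.
\]
By \eqref{eq:X} and \eqref{eq:YZ}, this weight satisfies the assumptions of
Corollary~\ref{cor:poincare}. Applying \eqref{eq:P} to $Z$ gives
$e\geq(d+1-o(1))\int\abs{Z}^2\d\mu-(d+1)\delta^2$. Since $\delta^2=o(e)$, inequality
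\eqref{eq:h} becomes $\int h^2\d\sigma\leq e/(d+1)+o(e)$. By \eqref{eq:dv} and \eqref{eq:area},
\[
  \int(1-\abs{Z}^2)\abs{\d Y}^d\d m\geq\int_{\{h\leq1/2\}}(1-h^2)^{d/2+1}\d\sigma
  \geq1-\frac{d+2}{2d+2}\,e-o(e).
\]
The left-hand side equals $E[X]+\delta-e$. Hence
\[
  \Bigl(\frac{d}{2d+2}-o(1)\Bigr)e\leq E[X]-1+\delta\leq2\delta+t\eta .
\]
Together with \eqref{eq:v}, this proves the theorem.\qed

\subsubsection{Theorem~\ref{thm:filling}}\label{sec:filling}

Let $\cH=L^2(M,m)$. Put $z_u=\abs{\d u}^{d/2}\in\cH$, and let $\cZ_\eta$ be the set of all $z_u$
with $u$ an $\eta$-bubble. For such a bubble, let $\theta=\d\sigma/\d\nu_u\leq1$. The map
\[
  J_u\colon L^2(\Sph^d,\sigma)\to\cH,\qquad J_u\phi=\bigl((\phi\sqrt\theta)\circ u\bigr)z_u,
\]
is an isometric embedding. Let $W_u=J_u\Phi(\Hyp^{d+1})$ be the corresponding model. Since
$z_{T_a\circ u}=(P_a\circ u)^{d/2}z_u$, it follows from \eqref{eq:nu} that
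\begin{equation}\label{eq:mobius}
  E[T_a\circ u]\leq1+\eta\max P_a^d,\qquad
  \norm{z_{T_a\circ u}-J_u\Phi(a)}^2\leq\eta\max P_a^d .
\end{equation}

\begin{lemma}\label{lem:local}
  For all $R,\epsilon>0$ there are $\eta\in(0,\epsilon)$ and $\delta>0$, depending only on $d$,
  $R$ and $\epsilon$, such that under \eqref{eq:H} every $\eta$-bubble $u$ has the following
  properties.
  \begin{enumerate}[label=\textup{(\alph*)}]
    \item Every point of $\cZ_\eta\cap B_{1/5}(z_u)$ lies within $\epsilon$ of $W_u$.
    \item If $a$ is at hyperbolic distance at most $R$ from $0$, then $J_u\Phi(a)$ lies within
      $\epsilon$ of $z_{T_a\circ u}$ and within $\epsilon$ of $\cZ_\eta$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  For (a), consider a sequence of pairs of $\eta$-bubbles $u,v$ with $\eta\to0$ and
  $\norm{z_u-z_v}\leq\frac15$, and let $\mu$ be the measure attached to $u$. Then
  $\norm{v_*\mu-\sigma}\leq\frac25+o(1)$. So along a subsequence $v_*\mu$ converges weakly to a
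  measure whose atoms have mass less than $\frac12$. By Hersch's lemma, there is a fixed
  M\"obius transformation $T$ with $\int T\circ v\,\d\mu\to0$. By \eqref{eq:mobius},
  Lemma~\ref{lem:rigid} applies to $T\circ v$. Along a further subsequence, it gives
  $O\in O(d+1)$ with $E[T\circ v-Ou]\to0$ and $T\circ v-Ou\to0$ in $\mu$-measure. The chain rule
  then yields $\norm{z_v-z_{T^{-1}\circ O\circ u}}\to0$, and $\dist(z_v,W_u)\to0$ by
  \eqref{eq:mobius}. Thus (a) holds for all small $\eta$.

  For (b), let $L$ be the maximum of $P_a^d$ over the points $a$ in question, so that
  $T_a\circ u$ is an $L\eta$-bubble. We may assume $C_d\geq1$. Take $t=1/(2C_dL)$ and
  $\delta=\eta/(2C_d)$. For small $\eta$, Theorem~\ref{thm:improve} gives an $\eta$-bubble $v$
  with $\norm{z_v-z_{T_a\circ u}}\leq\epsilon/2$. Now use \eqref{eq:mobius}.
\end{proof}

Fix a large $R=R(d)$, so that $W_u\cap B_{1/5}(z_u)$ consists of points as in (b); a further
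lower bound on $R$ will be imposed in Section~\ref{sec:limit}. Take $\epsilon$ small, and let
$\eta$ and $\delta$ be as in Lemma~\ref{lem:local}. From now on, $o(1)$ refers to
$\epsilon\to0$ and is uniform in $(M,g)$. The set $\cZ_\eta$ is nonempty, as we are about to
see. Lemma~\ref{lem:glue} gives a complete manifold $W\subset\cH$ of curvature $-1+o(1)$ that
is $o(1)$-close to $\cZ_\eta$.

\emph{An end of $W$.} Embed $(M,g)$ isometrically in a Euclidean space. For $p\in M$ and
$0<\rho\leq\rho_0$, put
\[
  z_{p,\rho}(x)=d^{d/4}\Bigl(\frac{2\rho}{\rho^2+\abs{x-p}^2}\Bigr)^{d/2},
\]
and give $M\times(0,\rho_0]$ the metric $g_+=(g+\d\rho^2)/\rho^2$. On $\R^d$, the same formula
describes the map $\Phi$ in the upper half-space model. Rescaling normal coordinates by
$\rho^{-1}$ and using dominated convergence, we see that the following statements hold once
$\rho_0$ is small enough, depending on $(M,g)$ and $\eta$.
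\begin{itemize}
  \item The map $(p,\rho)\mapsto z_{p,\rho}$ has $C^3$ norm at most $C$ with respect to $g_+$,
    and it induces a metric that is $o(1)$-close to $g_+$ in $C^1$.
  \item The product $\langle z_{p,\rho},z_{p',\rho'}\rangle$ is close to $1$ only if the two
    parameters are $g_+$-close.
  \item There is an $\eta$-bubble $u_{p,\rho}$ with $\norm{z_{u_{p,\rho}}-z_{p,\rho}}\leq\epsilon$.
    It is the inverse stereographic projection at scale $\rho$ in normal coordinates at $p$,
    cut off to a constant at a fixed distance from $p$.
\end{itemize}
By Remark~\ref{rem:project}, $\Psi(p,\rho)=p_W(z_{p,\rho})$ is a local diffeomorphism into $W$
that induces a metric $o(1)$-close to $g_+$ in $C^1$. It is injective on $g_+$-balls of a fixed
radius, and hence injective by the second statement. Its image is closed, since
$z_{p,\rho}\rightharpoonup0$ as $\rho\to0$.

Let $W_1$ be the component of $W$ containing this image, and set
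\[
  N=W_1\setminus\Psi\bigl(M\times(0,\rho_0/2)\bigr).
\]
This is a connected manifold with boundary diffeomorphic to $M$. In the metric $g_+$, the
boundary of $\{\rho\geq\rho_0/2\}$ is convex with principal curvatures equal to $1$. So
$\partial N$ is strictly convex.

\emph{Compactness of $N$.} The set $N$ is closed in $\cH$, and its intersection with any closed
ball of radius $r/2$ is compact. If $N$ is not compact, it therefore contains an infinite
sequence $w_j$ with mutual distances at least $r/2$ in $\cH$. Choose $\eta$-bubbles $u_j$ with
$\norm{z_{u_j}-w_j}=o(1)$. For a map $f$, write $\bar f(p,\rho)=\int f\,z_{p,\rho}^2\,\d m$.

Fix $\epsilon_1=\epsilon_1(d)$ such that every point of $W$ within $2\epsilon_1$ of
$\Psi(M\times(0,\rho_0/2])$ lies in the image of $\Psi$. Lemma~\ref{lem:rigid}, applied with
$u=u_{p,\rho}$ and $X=u_j$, gives $c=c(d)>0$ such that, for small $\epsilon$,
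\[
  \abs{\bar u_j(p,\rho)}\leq c\quad\Longrightarrow\quad\norm{z_{u_j}-z_{p,\rho}}\leq\epsilon_1 .
\]
If this happens with $\rho\leq\rho_0/2$, then $w_j$ lies in the compact set
$\Psi(M\times[\rho_0/2,\rho_0])$. After discarding finitely many terms, we thus have
$\abs{\bar u_j}\geq c$ on $M\times(0,\rho_0/2]$. Since $\bar u_j(\cdot,\rho)\to u_j$ uniformly as
$\rho\to0$, all the maps $\bar u_j(\cdot,\rho)\colon M\to\R^{d+1}\setminus\{0\}$ have odd degree.

Pass to a subsequence with $u_j\rightharpoonup u_\infty$ in $W^{1,d}(M,\Sph^d)$. For fixed
$\rho$, the maps $\bar u_j(\cdot,\rho)$ converge uniformly, so $\bar u_\infty(\cdot,\rho)$ is
nowhere zero and has odd degree. By \cite{SU}, there are smooth maps $v_i\colon M\to\Sph^d$
converging to $u_\infty$ strongly in $W^{1,d}$. The functions $\abs{\d v_i}^d$ are uniformly
integrable. By the Poincar\'e inequality, $\abs{\bar v_i(p,\rho)}\to1$ as $\rho\to0$, uniformly
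in $i$ and $p$. Hence, for a fixed small $\rho$ and large $i$, the maps $v_i$,
$\bar v_i(\cdot,\rho)$ and $\bar u_\infty(\cdot,\rho)$ are homotopic in
$\R^{d+1}\setminus\{0\}$. It follows that $E[u_\infty]\geq1$.

By lower semicontinuity and \eqref{eq:clarkson}, $\limsup_jE[\frac12(u_j-u_\infty)]\leq\eta$.
So all but finitely many $w_j$ lie within $o(1)$ of $\abs{\d u_\infty}^{d/2}$. For small
$\epsilon$, this contradicts their separation.\qed

\subsection{From the filling to the topology}

\subsubsection{The limit set}\label{sec:limit}

We keep the objects of Section~\ref{sec:filling}. The universal cover $\widetilde W$ of $W_1$ is
a Hadamard manifold of curvature at most $-\frac12$. Since $W_1$ deformation retracts onto $N$,
the preimage $\widetilde N$ of $N$ is connected. Being closed and locally convex, it is convex.
The group $\Gamma=\pi_1(N)$ is torsion-free and acts cocompactly on $\widetilde N$. So it is
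word-hyperbolic, and its boundary is the set $\mathcal{L}\subset\partial_\infty\widetilde W$ of
endpoints of rays contained in $\widetilde N$. See \cite{BH} for these facts.

For each $w\in\widetilde W$, the rays from $w$ identify $\partial_\infty\widetilde W$ with a
round $d$-sphere, whose metric we denote by $\angle_w$. A \emph{cap} is a closed ball of radius
at most $\pi/2$ in one of these metrics. Fix a point $w_*$ in the interior of $\widetilde N$,
and measure diameters with $\angle_{w_*}$. Radial projection from $w_*$ gives a diffeomorphism
\begin{equation}\label{eq:omega}
  \partial\widetilde N\cong\Sph^d\setminus\mathcal{L}.
\end{equation}

\begin{proposition}\label{prop:caps}
  If $R$ is large and $\epsilon$ is small, depending only on $d$, then every nonempty compact set
  $K\subset\mathcal{L}$ meets caps of arbitrarily small diameter whose boundaries are disjoint
  from $K$.
\end{proposition}

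If this fails, we will follow $K$ to smaller and smaller scales without leaving $N$, while
confining the corresponding bubbles to ever smaller subsets of $M$. The next lemma performs one
step.

\begin{lemma}\label{lem:cutoff}
  There is $\kappa=\kappa(d)>0$ such that for every large integer $k$ the following holds with
  some $\eta_1=\eta_1(d,k)>0$. Let $u$ be an $\eta_1$-bubble. Let $y_1,\dots,y_k\in\Sph^d$ satisfy
  $\dist(y_i,y_j)\geq\abs{i-j}/(2k)$, and put $a_i=(1-k^{-2})y_i$. Let $\chi\colon M\to[0,1]$ be
  Lipschitz, with $E[\chi]\leq\kappa^d$ and $\int\chi z_u^2\,\d m\geq\frac25$. Then there are an
  index $i$ and a Lipschitz function $\chi'\colon M\to[0,1]$ such that
  \begin{equation}\label{eq:step}
    E[\chi']\leq\kappa^d,\qquad m(\{\chi'>0\})\leq\tfrac12m(\{\chi>0\}),\qquad
    \int\chi'z_{T_{a_i}\circ u}^2\,\d m\geq\tfrac35 .
  \end{equation}
\end{lemma}

\begin{proof}
  Let $\psi_i\colon\Sph^d\to[0,1]$ be a smooth logarithmic cutoff, equal to $1$ on
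  $B_{k^{-3/2}}(y_i)$ and supported in $B_{1/(5k)}(y_i)$, with
  $\int\abs{\nabla\psi_i}^d\d\sigma\leq C(\log k)^{1-d}$. These functions have disjoint supports.
  For $\chi_i=\min\{4\chi,\psi_i\circ u\}$ we have
  \[
    E[\chi_i]\leq4^d\int_{\{\psi_i\circ u>0\}}\abs{\d\chi}^d\d m+\int\abs{\nabla\psi_i}^d\d\nu_u .
  \]
  So if $k$ is large in terms of $\kappa$, and $\eta_1$ is small, then the first two conditions
  in \eqref{eq:step} hold with $\chi'=\chi_i$ for at least $3k/4$ indices.

  It remains to show that the third condition holds for at least $k/2$ indices when $\eta_1$ is
  small. Suppose not, and take a sequence of counterexamples with $\eta_1\to0$ and $k$ fixed.
  After passing to a subsequence, the points $y_i$ converge, and Lemma~\ref{lem:compact} applied
  to $\chi$ gives a limit $f\colon\Sph^d\to[0,1]$ with $\norm{\nabla f}_d\leq C\kappa$ and
  $\int f\d\sigma\geq\frac25$. Moreover,
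  \begin{equation}\label{eq:limit}
    \int\chi_iz_{T_{a_i}\circ u}^2\,\d m\to\int\min\{4f,\psi_i\}\,P_{a_i}^d\,\d\sigma .
  \end{equation}
  Let $f_i$ be the mean of $f$ on $B_{k^{-2}}(y_i)$. Each point lies in at most $C(1+ks)$ of the
  balls $B_s(y_i)$. Summing the Poincar\'e inequality over dyadic radii $s\in[k^{-2},2\pi]$ and
  using H\"older's inequality, we get
  \[
    \frac1k\sum_i\Bigl|f_i-\int f\d\sigma\Bigr|
    \leq\frac Ck\sum_s\sum_i\norm{\nabla f}_{L^d(B_s(y_i))}
    \leq C\kappa\sum_s\Bigl(s+\frac1k\Bigr)^{1/d}\leq C\kappa .
  \]
  Hence $f_i\geq\frac25-C\kappa$ for at least $3k/4$ indices. Next, $P_{a_i}^d$ is comparable to
  $k^{2d}$ on $B_{k^{-2}}(y_i)$. So the Poincar\'e inequality for $f\circ T_{a_i}^{-1}$ and the
  conformal invariance of $\norm{\nabla f}_d$ give
  $\int\abs{f-f_i}P_{a_i}^d\d\sigma\leq C\kappa$. Finally, the probability measure
  $P_{a_i}^d\sigma$ gives the set $\{\psi_i=1\}$ a mass tending to $1$ as $k\to\infty$. For small
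  $\kappa$ and large $k$, the limit in \eqref{eq:limit} is therefore at least $\frac45$ for at
  least $3k/4$ indices. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:caps}]
  Let $H(w,\zeta)$ be the hemisphere $\{\angle_w(\cdot,\zeta)\leq\pi/2\}$. Suppose that $w'$ lies
  at distance $\ell$ from $w$ on the ray to $\zeta$. By comparison with curvature $-\frac12$, the
  $\angle_w$-diameter of $H(w',\zeta)$ tends to zero as $\ell\to\infty$, at a universal rate. Fix
  $k$ as in Lemma~\ref{lem:cutoff}, and let $\ell$ be the hyperbolic distance from $0$ to the
  sphere $\{\abs{a}=1-k^{-2}\}$. We take $k$ so large that the diameter above is less than
  $\pi/4$. We require $R\geq\ell+2$ and $\epsilon<\eta_1$.

  Suppose that, for some $s>0$, the boundary of every cap of diameter less than $s$ that meets
  $K$ also meets $K$. Call $w\in\widetilde N$ \emph{admissible} if $H(w,\zeta)$ has diameter less
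  than $s$ for some $\zeta\in K$. Points far along a ray from $w_*$ to $K$ are admissible. If $w$
  is admissible, there are $\zeta_1,\dots,\zeta_k\in K$ with $\angle_w(\zeta,\zeta_i)=i\pi/(4k)$.
  Let $w_i$ be the point at distance $\ell$ from $w$ on the ray to $\zeta_i$. It lies in
  $\widetilde N$ by convexity, and $H(w_i,\zeta_i)\subset H(w,\zeta)$. So each $w_i$ is again
  admissible.

  We use the same letters for the images of these points in $N\subset\cH$. Choose an
  $\eta$-bubble $u$ with $\norm{z_u-w}=o(1)$. By Lemma~\ref{lem:local}(b) and
  Remark~\ref{rem:project}, the map $p_W\circ J_u\Phi$ is a local diffeomorphism from the
  hyperbolic ball of radius $\ell+1$ into $W$. The metric it induces is $o(1)$-close to the
  hyperbolic one in $C^1$, and it takes a point $o(1)$-close to $0$ to $w$. Lifting the geodesics
  from $w$ to the $w_i$, we find points $y_i\in\Sph^d$ such that
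  \[
    \dist(y_i,y_j)\geq\frac{\abs{i-j}}{2k},\qquad
    \norm{w_i-z_{T_{a_i}\circ u}}=o(1),\qquad a_i=(1-k^{-2})y_i .
  \]

  Suppose now that $\chi\colon M\to[0,1]$ is Lipschitz, with $E[\chi]\leq\kappa^d$ and
  $\int\chi w^2\d m\geq\frac12$. For small $\epsilon$, Lemma~\ref{lem:cutoff} gives an admissible
  point $w_i$ and a function $\chi'$ with the same two properties, and with
  $m(\{\chi'>0\})\leq\frac12m(\{\chi>0\})$. Starting from $\chi=1$ and iterating, we obtain points
  $w\in N$ and sets $U\subset M$ of arbitrarily small measure with $\int_Uw^2\d m\geq\frac12$.
  This is impossible, because $N$ is a compact subset of $L^2(M,m)$.
\end{proof}

\begin{corollary}\label{cor:free}
  The group $\Gamma$ is free, and $\pi_1(\partial N)\to\pi_1(N)$ is an isomorphism.
\end{corollary}

\begin{proof}
  Applying Proposition~\ref{prop:caps} to a component of $\mathcal{L}$ shows that $\mathcal{L}$ is
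  totally disconnected. A hyperbolic group with totally disconnected boundary is virtually free
  \cite[Chapter~7]{GH}, and a finitely generated torsion-free virtually free group is free
  \cite{Sta2}.

  By Alexander duality, $\Sph^d\setminus\mathcal{L}$ is connected. In view of \eqref{eq:omega}, it
  remains to show that it is simply connected. Suppose that it contains a noncontractible loop
  $\gamma$. A null-homotopy has compact image, so by Zorn's lemma there is a minimal compact set
  $K\subset\mathcal{L}$ such that $\gamma$ is noncontractible in $\Sph^d\setminus K$. This set is
  nonempty. Choose a cap $B$ that meets $K$, misses $\gamma$, and satisfies
  $\partial B\cap K=\varnothing$. Then $K\setminus B$ is a proper compact subset of $K$, so  $\gamma$ contracts in its complement. Since $d\geq3$, the null-homotopy can be moved off the
  center of $B$ and then pushed radially out of the interior of $B$. It then avoids $K$, a
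  contradiction.
\end{proof}

\subsubsection{Theorem~\ref{thm:main}}

\emph{Consequences of \textup{(iii)}.} Fix $R$ and $\epsilon$ as in
Proposition~\ref{prop:caps}, and let $\delta$ be the corresponding constant from
Lemma~\ref{lem:local}. Put $\epsilon_d=\bigl((1+\delta)^{2/d}-1\bigr)\Lambda_1(\Sph^d)$. Under
(iii), some conformal class satisfies \eqref{eq:H}. So $M=\partial N$, where $N$ is aspherical
and $\pi_1(M)\cong\pi_1(N)$ is free, by Corollary~\ref{cor:free}.

Embed a bouquet of circles representing a basis of $\pi_1(N)$ in the interior of $N$, and let
$N_0$ be a regular neighborhood of it. Then $\partial N_0$ is a Schottky manifold, and
$N_0\hookrightarrow N$ is a homotopy equivalence. Let $N_1$ be the closure of $N\setminus N_0$.
The bouquet has codimension at least three, so both boundary components of $N_1$ include
isomorphically on fundamental groups. Excision in the universal cover shows that
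$\partial N_0\hookrightarrow N_1$ is a homotopy equivalence. By Poincar\'e--Lefschetz duality, so
is $M\hookrightarrow N_1$. Thus $N_1$ is an $h$-cobordism. Condition (i) follows in each of the
cases below.
\begin{itemize}
  \item If $d\geq5$, then $N_1$ is a product by the $s$-cobordism theorem, since free groups have
    trivial Whitehead group \cite{Sta1}.
  \item If $d=3$, a closed manifold with free fundamental group is a Schottky manifold by the
    prime decomposition \cite[Chapter~5]{Hem} and the Poincar\'e conjecture \cite{MT}.
  \item If $\Gamma$ is trivial, then $\mathcal{L}=\varnothing$, and \eqref{eq:omega} is a
    diffeomorphism $M\cong\Sph^d$.
  \item If $\Gamma\cong\mathbb{Z}$, the axis of a generator lies in the interior of
    $\widetilde N$, by strict convexity. Every ray orthogonal to the axis leaves $\widetilde N$,
    and it crosses the boundary once and transversally. So $M$ is diffeomorphic to the unit
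    normal bundle of a closed geodesic.
\end{itemize}

\emph{Proof of \textup{(i)} $\Rightarrow$ \textup{(ii)}.} We may assume $M\neq\Sph^d$. Remove
$2l$ disjoint round balls from $\Sph^d$ and join the boundary spheres in pairs by $l$ cylinders
$\Sph^{d-1}\times[0,L^2]$, where $L$ is a large integer. For a suitable $l$ and suitable gluing
isometries, this defines a conformal class on $M$. If each cylinder is cut along any
cross-section, the resulting manifold embeds conformally in $\Sph^d$.

Let $\tilde g$ be a unit-volume metric in this class. Each cylinder contains a segment of length
$L$ whose $\tilde g$-volume is at most $1/L$. Let $\chi$ equal $1$ outside these segments,
vanish on their middle cross-sections, and be linear in between. Then
$\int\abs{\d\chi}^d\leq ClL^{1-d}$. Cut along the middle cross-sections, and let $u$ be the
conformal embedding. By Hersch's lemma, we may assume that $\int\chi u\,\d v_{\tilde g}=0$. The
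components of $\chi u$ are Lipschitz on $M$. Using them as test functions and applying
H\"older's inequality, we obtain
\[
  \lambda_1(\tilde g)\Bigl(1-\frac lL\Bigr)\leq\norm{\d(\chi u)}_{L^d}^2
  \leq\Bigl(\Lambda_1(\Sph^d)^{1/2}+(ClL^{1-d})^{1/d}\Bigr)^2 .
\]
Letting $L\to\infty$ and using \eqref{eq:lower} gives (ii). The implication
(ii) $\Rightarrow$ (iii) is trivial.\qed

\subsubsection{Corollaries~\ref{cor:sphere} and~\ref{cor:cobordism}}

A finite free group is trivial, and the only simply connected Schottky manifold is $\Sph^d$. This
proves Corollary~\ref{cor:sphere}, and it also covers $\mathbb{RP}^d$ and
$\Sph^k\times\Sph^{d-k}$ in Corollary~\ref{cor:cobordism}. The fundamental group of
$\mathbb{T}^d$ is not free, so Theorem~\ref{thm:main} gives
$I_1(\mathbb{T}^d)\geq I_1(\Sph^d)+\epsilon_d$. Both $\mathbb{T}^d$ and $\Sph^d$ bound oriented
manifolds, so $I_1$ is invariant under neither oriented nor unoriented cobordism.\qed

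\end{document}
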